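\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate,enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\usepackage[capitalise]{cleveref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\crefname{observation}{Observation}{Observations}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pspace}{\textup{\textsf{PSPACE}}}
\newcommand{\pls}{\textup{\textsf{PLS}}}
\newcommand{\defi}[1]{\emph{#1}}

\title{On the Exponential Running Time and PSPACE-Hardness\\ of the LLL Algorithm with $\delta=1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The LLL algorithm reduces a lattice basis by swapping consecutive vectors that violate the Lov\'asz condition with parameter $\delta$.
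Lenstra, Lenstra, and Lov\'asz (1982) showed that it runs in polynomial time for every fixed $\delta<1$.
For the limiting value $\delta=1$, polynomial bounds are known in fixed dimension (Lenstra 2001, Akhavi 2003), and it has been open whether the algorithm is polynomial in general.
We show that it is not.
There are integer bases of dimension $N$, with entries of $O(N\log N)$ bits, that require at least $2^{(N-2)/4}$ swaps, however the swaps are chosen.
By simulating local search for Max-Cut, we also prove that computing the output of the original algorithm with $\delta=1$ is \pspace-hard.
\end{abstract}

\section{Introduction}

Lattice basis reduction asks for a basis of a given lattice whose vectors are short and nearly orthogonal.
The standard tool for this task is the LLL algorithm of Lenstra, Lenstra, and Lov\'asz~\cite{LLL82}.
It swaps two consecutive basis vectors whenever this multiplies the squared length of the earlier Gram--Schmidt vector by a factor smaller than a parameter $\delta\in(1/4,1]$.
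The larger $\delta$ is, the stronger is the guarantee on the output.
For $\delta=1$ every improvement is accepted, and the method is known as the \defi{optimal LLL algorithm}.
See~\cite{Ngu10} for a survey.

The optimal LLL algorithm is a local search algorithm in the sense of Johnson, Papadimitriou, and Yannakakis~\cite{JPY88}, since each swap lowers a positive integer potential.
For $\delta<1$ the potential drops by a constant factor.
This gives the classical bound of $O(N^2\log B/(1-\delta))$ swaps for $N$ integer vectors of length at most $B$.
For $\delta=1$ the argument yields termination, but no polynomial bound.

Whether the optimal LLL algorithm runs in polynomial time is a long-standing question~\cite{Len01,Akh03,Ngu10}.
Experiments going back to Lagarias and Odlyzko~\cite{LO85} suggest that it is fast on typical inputs.
The two-dimensional case is Gauss's algorithm, whose worst case was determined by Vall\'ee~\cite{Val91}.
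Lenstra~\cite{Len01} and Akhavi~\cite{Akh03} proved polynomial bounds for every fixed dimension.
To our knowledge, no superpolynomial lower bound was known for any way of choosing the swaps.

In this paper, we answer the question in the negative.
The lower bound holds for every pivot rule, that is, for every way of choosing among the available swaps.

\begin{restatable}{theorem}{thmexp}\label{thm:exp}
There is a constant $C$ with the following property.
For every $N\equiv 2\pmod 4$, there is a basis of $N$ vectors in $\Z^N$, with entries of $O(N\log N)$ bits, on which the LLL algorithm performs at least $2^{(N-2)/4}$ swaps.
This holds for every pivot rule and every $\delta$ with $1-2^{-CN\log N}\le\delta\le1$.
\end{restatable}

In particular, the factor $1/(1-\delta)$ in the classical bound cannot be replaced by a polynomial in $\log(1/(1-\delta))$.
For the pivot rule of~\cite{LLL82}, which always makes the leftmost available swap, we further show that the result of the computation is hard to obtain by any method.

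\begin{restatable}{theorem}{thmpspace}\label{thm:pspace}
Given an integer basis, it is \pspace-hard to compute the basis returned by the LLL algorithm with $\delta=1$ and the leftmost rule.
\end{restatable}

Both proofs use bases that are so close to orthogonal that the algorithm only permutes them.
It then acts as a sorting procedure in which the key of an element depends linearly on the set of elements before it (\cref{sec:scores}).
In \cref{sec:reduction}, we build gadgets for this procedure from a Max-Cut instance.
In \cref{sec:standard}, we show that certain \emph{standard orders} represent cuts and that the leftmost rule carries out improving flips on them.
The main tool is an auxiliary element that moves to the front and imposes large priority weights on the other elements.
These weights restore the initial order, and a second element cancels them, so that the whole computation is repeated.
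In \cref{sec:pivot}, we add two elements that prevent any pivot rule from cutting this repetition short.
The theorems are derived in \cref{sec:final}.

\paragraph{Comparison with earlier techniques.}
Our Max-Cut simulation is modeled on the proof by Heimann, Hoang, and Hougardy~\cite{HHH26} that $k$-Opt for the traveling salesman problem is \pls-complete for $k\ge15$.
They simulate Max-Cut flips on a class of standard tours, and they use priority weights, larger than all gadget weights, to give every other tour an improving move.
We borrow the first idea, and our priority weights resemble theirs.
What is new here is that the priority weights are switched on and off during the run, which lets us reuse the same gadgets exponentially often.
Obtaining a long run by executing a smaller instance several times is a common pattern; see, for example, Michel and Scott~\cite{MS24}.
Encoding a graph in the minors of a diagonally dominant matrix is familiar from determinant maximization~\cite{KLQ95}.
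Lower bounds for all pivot rules have recently been proved for $k$-Opt with small $k$~\cite{HHH25,HHH26b}, by constructions that we do not use.

\section{Preliminaries}\label{sec:prelim}

We write $\|\cdot\|$ for the Euclidean norm of a vector and the operator norm of a matrix.

\subsection{The LLL algorithm}

Let $b_1,\dots,b_N\in\Z^N$ be linearly independent.
For an index $x$ and a set $S$ of indices with $x\notin S$, let $D(x,S)$ be the squared distance of $b_x$ from the span of $\{b_y:y\in S\}$.
Let $b_1^*,\dots,b_N^*$ be the Gram--Schmidt vectors, and let $\mu_{ij}=\langle b_i,b_j^*\rangle/\|b_j^*\|^2$ for $j<i$.
The basis is \defi{size-reduced} if $|\mu_{ij}|\le1/2$ for all $j<i$.
The pair $(b_{k-1},b_k)$ satisfies the \defi{Lov\'asz condition} if
$\|b_k^*+\mu_{k,k-1}b_{k-1}^*\|^2\ge\delta\|b_{k-1}^*\|^2$.
With $S=\{1,\dots,k-2\}$, this reads
\begin{equation}\label{eq:lovasz}
D(k,S)\ge\delta\, D(k-1,S).
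\end{equation}
A size-reduced basis that satisfies~\eqref{eq:lovasz} for all $k$ is \defi{$\delta$-reduced}.

The \defi{LLL algorithm} alternates between two operations until the basis is $\delta$-reduced.
It size-reduces the basis by subtracting integer multiples of earlier vectors from later ones, and it \defi{swaps} a pair that violates~\eqref{eq:lovasz}.
A \defi{pivot rule} selects the pair.
The algorithm of~\cite{LLL82} tests the pair $(b_{k-1},b_k)$ only when $b_1,\dots,b_{k-1}$ are reduced, so it follows the \defi{leftmost rule}.
Implementations differ in when they size-reduce.
This will not matter, because size reduction never changes our bases.

\subsection{Max-Cut/Flip}

A Max-Cut instance $(H,w)$ is a graph $H$ with integer edge weights $w$.
We identify a \defi{cut} with one of its sides $X\subseteq V(H)$.
Its \defi{value} is the total weight of the edges with exactly one endpoint in $X$.
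For a vertex $v$, put
\[
\varphi_v(X)=\sum_{uv\in E(H):\,u\in X}w(uv)-\sum_{uv\in E(H):\,u\notin X}w(uv).
\]
This number does not depend on whether $v\in X$.
Removing $v$ from $X$ raises the value by $\varphi_v(X)$, and adding $v$ to $X$ raises it by $-\varphi_v(X)$.
Either operation is a \defi{flip}, and it is \defi{improving} if the value strictly increases.
A cut without an improving flip is \defi{locally optimal}.

We use one published hardness result.

\begin{theorem}[\cite{PSY90,SY91}; see also~\cite{Yan97}]\label{thm:flip}
Given a Max-Cut instance and a cut $X$, it is \pspace-hard to compute a locally optimal cut that can be reached from $X$ by improving flips.
\end{theorem}

Any reachable local optimum is accepted as an answer here.
This form of the statement follows because Max-Cut/Flip is \pls-complete under tight reductions, which preserve reachability.
Hardness of a search problem is meant with respect to polynomial-time reductions that make one query.

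\section{Score systems}\label{sec:scores}

We first describe a sorting procedure and show that the LLL algorithm can imitate it.

\begin{definition}[Score system]
A \defi{score system} consists of a finite set $E$ of numbered elements, an integer \defi{base score} $d(x)$ for each $x\in E$, and an integer \defi{coupling} $c(x,y)=c(y,x)$ for each pair of distinct elements.
The \defi{score} of $x$ under a set $S\subseteq E\setminus\{x\}$ is
\[
s_x(S)=d(x)+\sum_{y\in S}c(x,y).
\]
We say that $y$ is \defi{below} $x$ under $S$ if $s_y(S)<s_x(S)$, or if the two scores are equal and $y$ has the smaller number.
The \defi{height} of the system is the maximum of $1$ and the numbers $|d(x)|+\sum_y|c(x,y)|$ for $x\in E$.
\end{definition}

The height bounds the absolute value of every score.
Couplings that we do not specify are zero.
When we add elements to a system, the old elements keep their numbers.

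Consider an order of $E$ in which $x$ is directly followed by $y$.
The \defi{prefix} of this pair is the set $S$ of elements before $x$.
Swapping $x$ and $y$ is \defi{improving} if $y$ is below $x$ under $S$.
An order with no improving swap is \defi{stable}.

\begin{lemma}\label{lem:lattice}
Given a score system with $N\ge2$ elements and height $K$, we can compute in polynomial time linearly independent vectors $b_x\in\Z^N$ for $x\in E$, with entries bounded by $(NK)^{O(1)}$, and a number $\theta\ge(NK)^{-O(1)}$, such that the following holds for every order of the vectors and every $\delta\in(1-\theta,1]$.
\begin{enumerate}[(a)]
\item All Gram--Schmidt coefficients have absolute value less than $1/2$.
\item A consecutive pair violates the Lov\'asz condition if and only if swapping the corresponding elements is improving.
\end{enumerate}
\end{lemma}

\begin{proof}
We first remove ties.
Number the elements $0,\dots,N-1$ in their given order, multiply all base scores and couplings by $N$, and add to each base score the number of its element.
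Now $y$ is below $x$ under $S$ exactly when $s_y(S)\le s_x(S)-1$.
All base scores and couplings have absolute value at most $K_1:=2NK$.

Put $P=NK_1^2$, $Q=2NP$, and $\eps=1/(100Q^3)$.
Define a symmetric matrix $A$ with zero diagonal and a diagonal matrix $Z$ by
\[
A_{xy}=P-c(x,y)\quad(x\ne y),\qquad Z_{xx}=4P\,d(x)-\tfrac12\sum_yA_{xy}^2 .
\]
Since $|A_{xy}|\le2P$, we have $\|A\|\le Q$ and $\|Z\|\le4PK_1+2NP^2\le Q^2$.
Let $b_x$ be column $x$ of $I+\eps A+\eps^2Z$.
Multiplying all vectors by $2\eps^{-2}$ gives integer entries of the required size and does not affect (a) or (b).
We therefore work with the unscaled vectors.

Their Gram matrix is
\[
G=I+2\eps A+\eps^2(A^2+2Z)+\eps^3(AZ+ZA)+\eps^4Z^2 .
\]
With $\eta:=\eps Q\le1/100$, this gives
\begin{equation}\label{eq:gram}
\|G-I\|\le3\eta,\qquad \|G-I-2\eps A\|\le4\eta^2,\qquad |G_{xx}-1-8P\eps^2d(x)|\le3\eta^3 .
\end{equation}
In particular, the vectors are linearly independent.

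Fix $S\subset E$ and project the vectors outside $S$ orthogonally to those in $S$.
The Gram matrix of the projections is a Schur complement of $G$, so its inverse is a principal submatrix of $G^{-1}$.
Its eigenvalues therefore lie in $[1-3\eta,1+3\eta]$.
Its diagonal entries lie in the same interval, and its other entries have absolute value at most $3\eta$.
Every Gram--Schmidt coefficient is the quotient of an off-diagonal entry and a diagonal entry of such a matrix.
This proves (a).

For (b), let $x\notin S$, let $G_S$ be the principal submatrix of $G$ on $S$, and let $g=(G_{yx})_{y\in S}$.
Then $D(x,S)=G_{xx}-g^{\mathsf T}G_S^{-1}g$.
Put $g_0=(2\eps A_{yx})_{y\in S}$.
By~\eqref{eq:gram},
\[
\|g\|\le3\eta,\qquad \|g_0\|\le2\eta,\qquad \|g-g_0\|\le4\eta^2,\qquad \|G_S^{-1}-I\|\le5\eta .
\]
Hence $g^{\mathsf T}G_S^{-1}g$ differs from $\|g\|^2$ by at most $45\eta^3$, and $\|g\|^2$ differs from $\|g_0\|^2$ by at most $18\eta^3$.
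Expanding $\|g_0\|^2=4\eps^2\sum_{y\in S}(P-c(x,y))^2$, we obtain
\[
D(x,S)=1+\eps^2\Big(8P\,s_x(S)-4P^2|S|-4\sum_{y\in S}c(x,y)^2\Big)+e,
\qquad |e|\le66\eta^3\le\eps^2 .
\]
The term $4\sum_{y\in S}c(x,y)^2$ lies between $0$ and $4P$.
Thus, if $y$ is below $x$ under $S$, then
\[
D(x,S)-D(y,S)\ge\eps^2(8P-4P-2)\ge2\eps^2 .
\]
As $D(x,S)\le2$, it follows that $D(y,S)\le(1-\eps^2)D(x,S)$.

Set $\theta=\eps^2$.
If $y$ is below $x$ under $S$, the pair $(b_x,b_y)$ with prefix $S$ violates~\eqref{eq:lovasz}.
Otherwise $x$ is below $y$, so $D(y,S)>D(x,S)$ and~\eqref{eq:lovasz} holds.
\end{proof}

By \cref{lem:lattice}, the executions of the LLL algorithm on these vectors are exactly the maximal sequences of improving swaps.
In particular, every sequence of improving swaps is finite.
From now on we work with score systems only.

\section{The main reduction}\label{sec:reduction}

Let $(H,w)$ be a Max-Cut instance with vertices $v_1,\dots,v_n$, and let $W=\sum_{e\in E(H)}|w(e)|$.
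We construct score systems $\Sigma_0,\dots,\Sigma_n$, each extending the previous one.
They use three types of gadgets.
The \emph{cut gadget} stores a cut.
The \emph{round gadget} offers each vertex the opportunity to flip.
Each \emph{doubling gadget} causes everything constructed before it to run twice.

\subsection{The cut gadget}

The \defi{cut gadget} has the element set $U=V(H)\cup\{\ell,r\}$.
For the vertices, we set
\[
d(v)=-2\sum_{uv\in E(H)}w(uv),\qquad c(u,v)=4w(uv)\quad\text{for }uv\in E(H).
\]
Thus, for $S\subseteq U\setminus\{v\}$, the score of $v$ is $2\varphi_v(S\cap V(H))$, which lies in $[-2W,2W]$.
With $B=4W+2$, we set
\[
d(\ell)=B,\qquad d(r)=2B,\qquad c(\ell,r)=-3B .
\]
The elements $\ell$ and $r$ form a wall between the two sides of the cut.

An order of $U$ is \defi{standard} if $\ell$ is directly followed by $r$.
Its \defi{cut} is the set of vertices before $\ell$.

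\subsection{The round gadget}

A vertex can cross the wall only if its score is shifted.
We define \defi{shifts} $\tau_0,\dots,\tau_{2n+1}\colon U\to\Z$ by
\[
\tau_{2i-1}(v_i)=B-1,\qquad \tau_{2i}(v_i)=-(B-1)\qquad(1\le i\le n),
\]
with all other values zero.
In particular, $\tau_0=\tau_{2n+1}=0$.

The \defi{round gadget} consists of new elements $p_1,\dots,p_{2n+1}$ with
\[
c(p_j,x)=\tau_j(x)-\tau_{j-1}(x)\qquad(x\in U).
\]
Let $K_0$ be the height of the resulting system when all $d(p_j)$ are zero.
We then set $d(p_j)=-3jK_0$.
This completes $\Sigma_0$.
Its set of \defi{auxiliary elements} is $Y_0=\{p_1,\dots,p_{2n+1}\}$, and their \defi{start order} is $\alpha_0=(p_1,\dots,p_{2n+1})$.

Under any set, the score of $p_j$ is within $K_0$ of $-3jK_0$, and the score of an element of $U$ is within $K_0$ of zero.
This gives the following.

\begin{observation}\label{obs:round}
Under every set, $p_j$ is below all elements of $U\cup\{p_1,\dots,p_{j-1}\}$.
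If $p_1,\dots,p_j$ are the only auxiliary elements in a prefix, their effect on $U$ is to add $\tau_j$ to the base scores.
\end{observation}

\subsection{Doubling gadgets}

Suppose that $\Sigma_i$ has been constructed, with auxiliary elements $Y_i$, start order $\alpha_i$, and height $K$.
Put $m=|Y_i|$, $M=3K$, and $L=3Mm^2$.
We give each $y\in Y_i$ a \defi{priority} $\lambda(y)\in\{1,\dots,m\}$, namely its position in $\alpha_i$.
The elements of $U$ have priority zero.

The \defi{doubling gadget} consists of two new elements $q$ and $q'$, with
\[
d(q)=-L,\qquad d(q')=-2L,\qquad c(q,x)=M\lambda(x),\qquad c(q',x)=-M\lambda(x)
\]
for $x\in U\cup Y_i$.
Adding it to $\Sigma_i$ gives $\Sigma_{i+1}$, with $Y_{i+1}=Y_i\cup\{q,q'\}$ and $\alpha_{i+1}=\alpha_i\,q\,q'$.

\begin{observation}\label{obs:double}
The following holds in $\Sigma_{i+1}$.
\begin{enumerate}[(a)]
\item Under every set, $q$ is below all elements of $\Sigma_i$, and $q'$ is below all other elements.
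\item Under a set that contains $q$ but not $q'$, an element of $\Sigma_i$ is below every element of larger priority.
\item Under a set that contains both $q$ and $q'$, or neither, the elements of $\Sigma_i$ have the same scores as in $\Sigma_i$.
\end{enumerate}
\end{observation}

For (a), note that the score of $q'$ is at most $-2L$, the score of $q$ lies in $[-L,-2Mm^2]$, and all other scores are at least $-K-Mm>-2Mm^2$.
Part (b) follows from $M>2K$, and (c) from $c(q,x)+c(q',x)=0$.

The couplings of the round gadget telescope, and the doubling gadgets have no couplings with $U$.
Hence, for every $i$,
\begin{equation}\label{eq:zero}
\sum_{y\in Y_i}c(x,y)=0\qquad\text{for all }x\in U.
\end{equation}
Each doubling gadget multiplies the height by at most $21m^2$.
So $\Sigma_n$ has $5n+3$ elements, its numbers have polynomially many bits, and it can be constructed in polynomial time.

\section{Standard orders}\label{sec:standard}

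We now relate the swaps in $\Sigma_n$ to flips in $H$.
We begin with the cut gadget alone.

\begin{lemma}\label{lem:phase}
Add a shift $\tau_j$ to the base scores of the cut gadget.
Starting from a standard order with cut $X$, every maximal sequence of improving swaps ends in a standard order.
Its cut is
\begin{itemize}
\item $X\setminus\{v_i\}$, if $j=2i-1$, $v_i\in X$, and $\varphi_{v_i}(X)>0$;
\item $X\cup\{v_i\}$, if $j=2i$, $v_i\notin X$, and $\varphi_{v_i}(X)<0$;
\item $X$ in all other cases.
\end{itemize}
\end{lemma}

\begin{proof}
When $\ell$ and $r$ are compared, their scores are $B$ and $2B$, so $\ell$ always stays before $r$.
Consequently, whenever $\ell$ or $r$ is compared with a vertex, its score is $B$ or $-B$, respectively.
A vertex with shift zero has a score in $[-2W,2W]$.
It cannot pass $\ell$ from the left or $r$ from the right, so it remains on its side of the wall.
This settles the case $\tau_j=0$.

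Otherwise, let $v$ be the unique vertex with a nonzero shift.
Whenever $v$ is compared with $\ell$ or $r$, the vertices in the prefix are exactly those of $X\setminus\{v\}$.

\textbf{Case 1: $\tau_j(v)=B-1$.}
The score of $v$ always exceeds $2W$.
If $v\notin X$, then $v$ cannot pass $r$.
If $v\in X$, then $v$ can pass $\ell$ if and only if $2\varphi_v(X)+B-1>B$, that is, $\varphi_v(X)>0$.
So the wall stays intact and the cut unchanged, unless $v\in X$ and $\varphi_v(X)>0$.
In that case, no order with $v$ before $r$ is stable: the successor of $v$ is another vertex, $\ell$, or $r$, and each of these is below $v$.
Thus $v$ ends up after $r$.

\textbf{Case 2: $\tau_j(v)=-(B-1)$.}
The score of $v$ is always less than $-2W$.
If $v\in X$, then $v$ cannot pass $\ell$.
If $v\notin X$, then $v$ can pass $r$ if and only if $2\varphi_v(X)-B+1<-B$, that is, $\varphi_v(X)<0$.
If these last two conditions hold, then no order with $v$ after $\ell$ is stable, because $v$ is below its predecessor.
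Thus $v$ ends up before $\ell$.
\end{proof}

Let $R(X)$ be the cut obtained from $X$ by applying the rule of \cref{lem:phase} for $j=1,\dots,2n$ in turn.
We call this a \defi{round}.
A round makes only improving flips.
If it makes none, then every vertex has been tested against $X$, so $X$ is locally optimal.
A sequence of improving flips cannot repeat a cut, and there are $2^n$ cuts.
Hence we have the following.

\begin{observation}\label{obs:rounds}
The cut $R^{2^n}(X)$, obtained after $2^n$ rounds, is locally optimal and can be reached from $X$ by improving flips.
\end{observation}

We will repeatedly use two properties of the leftmost rule.
First, it makes any initial segment of an order stable before it moves a later element.
Second, suppose that a stable initial segment is followed by an element that is below all elements of the segment under every set.
Then the rule moves this element to the front, with no other swap in between.

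\begin{lemma}\label{lem:simulate}
Let $0\le i\le n$, and let $\rho$ be a standard order with cut $X$.
In $\Sigma_i$, the leftmost rule started at $\rho\,\alpha_i$ ends in an order $\alpha'\rho'$, where $\alpha'$ is an order of $Y_i$ and $\rho'$ is a standard order with cut $R^{2^i}(X)$.
\end{lemma}

\begin{proof}
We use induction on $i$.
For $i=0$, the rule first makes $\rho$ stable, which preserves the cut by \cref{lem:phase}.
By \cref{obs:round}, the elements $p_1,p_2,\dots$ then move to the front one at a time.
After $p_j$ has arrived, the order begins with $p_j,\dots,p_1$, followed by the elements of $U$.
These are made stable under the shift $\tau_j$ before $p_{j+1}$ moves, and none of them passes any of $p_1,\dots,p_j$.
By \cref{lem:phase}, the final order is $p_{2n+1}\cdots p_1\,\rho'$, where $\rho'$ is standard with cut $R(X)$.

Now assume the statement for $i$, and start at $\rho\,\alpha_i\,q\,q'$ in $\Sigma_{i+1}$.
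The run has three stages.

\textbf{Stage 1: the first run.}
The rule first makes $\rho\,\alpha_i$ stable.
By induction, it reaches $\alpha'\rho'\,q\,q'$, where $\rho'$ is standard with cut $R^{2^i}(X)$.
As $\alpha'\rho'$ is stable, \eqref{eq:zero} shows that $\rho'$ is also stable in the cut gadget alone.

\textbf{Stage 2: the reset.}
By \cref{obs:double}(a), $q$ moves to the front.
The rule then makes the initial segment $q\,\alpha'$ stable, which by \cref{obs:double}(b) turns it into $q\,\alpha_i$.
Next, the elements of $\rho'$ pass through $\alpha_i$ one at a time, since they have priority zero.
Each of them stops directly behind its predecessor in $\rho'$, or behind $q$ if it is the first.
Indeed, the prefix then contains only $q$ and elements of $U$, the couplings between $q$ and $U$ are zero, and $\rho'$ is stable in the cut gadget.
The stage ends in the order $q\,\rho'\alpha_i\,q'$.

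\textbf{Stage 3: the second run.}
Now $q'$ moves to the front, and neither $q'$ nor $q$ moves again.
By \cref{obs:double}(c), the remaining order $\rho'\alpha_i$ evolves as in $\Sigma_i$.
By induction, we end in $q'q\,\alpha''\rho''$, where $\rho''$ is standard with cut $R^{2^i}(R^{2^i}(X))=R^{2^{i+1}}(X)$.
\end{proof}

\section{No shortcut for other pivot rules}\label{sec:pivot}

The proof of \cref{lem:simulate} relies on the leftmost rule in two places: $q$ waits for the first run, and $q'$ waits for the reset.
Another pivot rule could move them early.
In this section, we enforce the waiting through the scores themselves.
Only the length of the run matters now, so we omit the cut gadget.

\begin{definition}
Consider a score system together with a \defi{start order} and a marked element $z$.
It is a \defi{$T$-timer} if every sequence of improving swaps from the start order satisfies the following.
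\begin{enumerate}[(T1)]
\item If it ends with $z$ in the last position, then it has at least $T$ swaps.
\item If it ends in a stable order, then it ends with $z$ in the last position.
\end{enumerate}
\end{definition}

On a $T$-timer, every pivot rule needs at least $T$ swaps.

\begin{lemma}\label{lem:timer}
From a $T$-timer with $N\ge2$ elements and height $K$, we can construct a $2T$-timer with $N+4$ elements and height at most $100KN^2$.
\end{lemma}

\begin{proof}
We call the given elements \defi{old}.
The priority $\lambda(x)\in\{1,\dots,N\}$ of an old element is its position in the given start order $\pi$.
Put $M=4K$ and $L=7MN^2$.
We write $[\,\cdot\,]$ for the indicator of a condition.

We add four elements $t_1,\dots,t_4$, keep $z$ as the marked element, and use the start order $\pi\,t_1t_2t_3t_4$.
The couplings with an old element $x$, and four constants $e_i$, are as follows.
\[
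\begin{array}{c|c|c|l}
i& c(t_i,x)& e_i&\text{purpose of }t_i\\\hline
1& 2M[x=z]& -M&\text{waits for the first run}\\
2& M\lambda(x)-2M[x=z]& -M(N^2+1)&\text{switches the priorities on}\\
3& M& M/2&\text{waits for the reset}\\
4& -M\lambda(x)-M& -M&\text{switches the priorities off}
\end{array}
\]
We set $d(t_1)=e_1$.
For $i\ge2$, we set $d(t_i)=e_i+L$ and $c(t_{i-1},t_i)=-L$.
The height of the new system is at most $3L+3MN^2\le100KN^2$.

For a set $S$ of old elements, let $f_i(S)=e_i+\sum_{x\in S}c(t_i,x)$.
This is the score of $t_i$ under $S\cup\{t_1,\dots,t_{i-1}\}$, and $|f_i(S)|\le3MN^2$.
The score of $t_{i+1}$ under the same set is $f_{i+1}(S)+L>f_i(S)$.
Hence $t_1,\dots,t_4$ never change their relative order.

They divide the old elements into five \defi{zones}: zone $0$ lies before $t_1$, zone $i$ between $t_i$ and $t_{i+1}$, and zone $4$ after $t_4$.
In zones $0,1,2,3,4$, respectively, the score of an old element $x$ exceeds its score in the old system by
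\[
0,\qquad 2M[x=z],\qquad M\lambda(x),\qquad M\lambda(x)+M,\qquad 0 .
\]
Recall that scores in the old system have absolute value at most $M/4$.
We obtain the following rules for two consecutive old elements.
\begin{itemize}
\item In zones $0$ and $4$, their swap is improving exactly when it is improving in the old system, under the old elements of their prefix.
\item In zones $2$ and $3$, their swap is improving exactly when the first has the larger priority.
\end{itemize}

Next, let an old element $x$ be adjacent to $t_i$, and let $S$ be the set of old elements in their prefix.
Whichever of the two comes first, the comparison is between $f_i(S)$ and the score that $x$ has in zone $i-1$.
If $f_i(S)$ is smaller, we say that $t_i$ is \defi{open} for $x$.
In that case $x$ can move from zone $i-1$ to zone $i$, but not back.
If $f_i(S)$ is larger, only the backward move is improving.
No ties occur, and the table gives the following.
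\begin{itemize}
\item $t_1$ is open for $x$ exactly when $z\notin S$, since $f_1(S)=-M+2M[z\in S]$.
\item $t_2$ and $t_4$ are always open, since $f_2(S),f_4(S)\le-M$.
\item $t_3$ is open for $x$ exactly when $\lambda(x)\ge|S|+1$, since $f_3(S)=M(|S|+1/2)$.
\end{itemize}

Now fix a sequence of improving swaps from the start order.
We claim that it maintains two invariants.
\begin{enumerate}[(I1)]
\item Until $z$ leaves zone $0$, all old elements are in zone $0$. Afterwards, no element returns to zone $0$.
\item There are $0\le j\le j'\le N$ such that zone $3$ consists of the elements with priorities $j+1,\dots,j'$, in this order, and zone $4$ consists of those with priorities larger than $j'$.
\end{enumerate}
For (I1), while $z$ is in zone $0$, the element $t_1$ is open for its predecessor only if that predecessor is $z$.
Once $z$ has left zone $0$, it is not in the prefix of any pair containing $t_1$, so $t_1$ is always open.

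Invariant (I2) holds initially with $j=j'=N$.
Zones $0$ to $2$ together contain the priorities $1,\dots,j$.
For the last element of zone $2$ we have $|S|=j-1$, so it can enter zone $3$ only if its priority is $j$.
For the first element of zone $3$ we have $|S|=j$ and priority $j+1$, so it cannot move back.
There is no improving swap inside zone $3$.
The last element of zone $3$ may enter zone $4$, which lowers $j'$ by one, and nothing leaves zone $4$.
This proves (I2).

Define the \defi{virtual order} of the old elements by listing the priorities $1,\dots,j'$ in increasing order, followed by zone $4$ in its current order.
It equals $\pi$ at the start.
By (I2), it changes only through swaps inside zone $4$, and each of these is an improving swap of the virtual order in the old system.

We verify (T1).
Suppose that the sequence ends with $z$ last.
Just before $z$ left zone $0$, it was last among the old elements.
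By (I1), all swaps up to that point were improving swaps of the old system, starting from $\pi$.
So there were at least $T$ swaps inside zone $0$.
At the end, $z$ is also last in the virtual order, so there were at least $T$ swaps inside zone $4$.
The total is at least $2T$.

It remains to verify (T2).
Suppose that the sequence ends in a stable order.
If $z$ is still in zone $0$, then by (I1) this zone holds a stable order of the old system reached from $\pi$.
Then $z$ directly precedes $t_1$, which is open for it, a contradiction.
So $z$ has left zone $0$, and $t_1$, $t_2$, and $t_4$ are all open.
By stability, zones $0$, $1$, and $3$ are empty.
If zone $2$ is nonempty, then it consists of the priorities $1,\dots,j$, in increasing order by stability.
But then $t_3$ is open for its last element, again a contradiction.
Hence all old elements are in zone $4$, and they form the virtual order.
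This order is stable in the old system and was reached from $\pi$, so $z$ is last.
\end{proof}

\section{Exponential running time and PSPACE-hardness for $\delta=1$}\label{sec:final}

We can now combine the constructions with \cref{lem:lattice}.

\thmexp*
\begin{proof}
Take two elements $z$ and $y$ with $d(z)=1$, $d(y)=0$, and start order $(z,y)$.
This is a $1$-timer of height one.
Applying \cref{lem:timer} $i=(N-2)/4$ times gives a $2^i$-timer with $N$ elements and height at most $(100N^2)^i=2^{O(N\log N)}$.
\cref{lem:lattice} turns it into integer vectors with entries of $O(N\log N)$ bits, and $\theta>2^{-CN\log N}$ for a suitable constant $C$.
List the vectors in the start order.
Size reduction never changes them, and every execution of the LLL algorithm is a sequence of improving swaps that ends in a stable order.
By (T2) and (T1), it has at least $2^i$ swaps.
\end{proof}

\thmpspace*
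\begin{proof}
Given $(H,w)$ and a cut $X$, construct $\Sigma_n$ and choose any standard order $\rho$ with cut $X$.
Compute the vectors of \cref{lem:lattice} and list them in the order $\rho\,\alpha_n$.
This takes polynomial time.
The LLL algorithm returns a permutation of these vectors.
By \cref{lem:simulate}, the vertices $v$ for which $b_v$ precedes $b_\ell$ in the output form the cut $R^{2^n}(X)$.
By \cref{obs:rounds}, this cut is locally optimal and reachable from $X$.
The claim follows from \cref{thm:flip}.
\end{proof}

\section{Concluding remark}

We have shown that the LLL algorithm with $\delta=1$ takes exponentially many swaps in the worst case under every pivot rule, and that its output under the original rule is \pspace-hard to compute.
Two questions are left open by our method.
\begin{itemize}
\item Can some other algorithm find a $1$-reduced basis in polynomial time?
Our theorems concern the bases that LLL can reach from a given input, and they do not show that finding an arbitrary $1$-reduced basis is \pls-hard.
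In fact, this is easy for our lattices: repeatedly appending the element that is lowest under the set already chosen gives a stable order.

\item Is there a superpolynomial lower bound for LLL with deep insertions, or for the BKZ algorithm~\cite{SE94}, when $\delta<1$ is fixed?
All improvements in our instances are tiny, so these algorithms would accept none of them.
\end{itemize}

\end{document}
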